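# A proof of Orlov's conjecture on Rouquier dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bounded derived category of coherent sheaves on a smooth variety of dimension $d$, over any field, has Rouquier dimension $d$. The proof represents the Hochschild fundamental class by an element of the algebraic $K$-theory of nilpotent endomorphisms. We then show by dévissage that composites of ghost maps annihilate such elements.

## 1. Introduction

Let $G$ be an object of a triangulated category $\mathcal T$. Write $\langle G\rangle_n$ for the direct summands of objects built from finite sums of shifts of $G$ using at most $n-1$ cones. The *Rouquier dimension* $\dim\mathcal T$ is the least $d$ such that $\mathcal T=\langle G\rangle_{d+1}$ for some $G$.

Bondal and Van den Bergh [BV] proved that the derived category of a variety has a single compact generator, and Petit [Pet] extended this to deformation quantization modules. The basic quantitative question is how many cones are needed. For smooth quasi-projective $X$, Rouquier [Rou] proved
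$$\dim X\le \dim D^b(\operatorname{coh}X)\le 2\dim X .$$
His lower bound holds for every reduced separated scheme of finite type over a field. Orlov [Orl, Conjecture 10] conjectured that it is an equality for all smooth quasi-projective schemes.

The conjecture was known for special classes, including:

- affine varieties, projective spaces, quadrics and Grassmannians [Rou];
- curves [Orl];
- del Pezzo surfaces and some other varieties with tilting objects [BF];
- some blow-ups of projective spaces [Pir] and some varieties accessible by mirror symmetry [BC];
- toric varieties [FH, HHL] and quasi-affine varieties [Ola].

Olander [Ola] also showed that the *infinite* family $\{\mathcal O(m)\}_{m\in\mathbb Z}$ generates in $\dim X$ steps. The general problem is recorded as open in [Lan]. To my knowledge it was open even for K3 surfaces and abelian surfaces.

**Theorem A.** *Let $X$ be a smooth separated scheme of finite type and of dimension $d$ over a field. Then $\dim D^b(\operatorname{coh}X)=d$.*

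**Corollary B.**

1. *If $X$ is a variety with rational singularities in characteristic zero, then $\dim D^b(\operatorname{coh}X)=\dim X$.*
2. *Let $\mathcal A_X$ be a formal deformation algebroid on a smooth complex variety of dimension $d$. Petit's category $\mathsf D_{\rm qcc}(\mathcal A_X)$ has a compact generator $\mathcal G$ such that every $\mathcal M\in \mathsf D^b_{\rm coh}(\mathcal A_X)$ with $\hbar^r\mathrm{id}_{\mathcal M}=0$ lies in $\langle \mathcal G\rangle_{r(d+1)}$.*

**Outline.** Suppose for simplicity that $X$ is projective over $\mathbb Q$. Call a morphism $f$ a *$G$-ghost* if $H^*(X,f\otimes G)=0$. We need a $G$ for which every composite of $d+1$ ghosts vanishes. By Serre duality, it is enough to show that every such composite $\varphi\colon E\otimes\omega^{-1}\to E[d]$ has trace zero.

This trace is the pairing of $\varphi$ with a fundamental class in Hochschild homology. By Goodwillie's theorem, that class comes from $K_{d+1}$ of the square-zero thickening $\mathcal O_X\oplus\omega^{-1}$. Hence it comes from the $K$-theory of nilpotent maps $V\to V\otimes\omega^{-1}[1]$. The main new ingredient, Theorem 3.2, shows that $\varphi$ annihilates this $K$-theory class once $G$ is large enough. The resulting $G$ is not explicit.

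Section 5 deals with general ground fields, and Section 6 allows $X$ to be non-proper.

## 2. Conventions and cited results

Stable categories are stable $\infty$-categories, functors are derived, and $t$-structures are indexed homologically.

A *pair* $(\mathcal C,M)$ is a small stable category with an exact endofunctor. A *morphism of pairs* $(F,\varphi)\colon(\mathcal C,M)\to(\mathcal C',M')$ is an exact functor $F$ with a natural transformation $\varphi\colon FM\to M'F$.

Let $\operatorname{End}(\mathcal C,M)$ be the stable category of objects $V$ equipped with a map $\psi\colon V\to MV$. It is functorial in the pair, and its mapping spectra are
$$\hom((V,\psi),(V',\psi'))=\operatorname{fib}\big(\hom(V,V')\to\hom(V,MV')\big).\tag{1}$$
Let $\operatorname{Nil}(\mathcal C,M)$ be the stable subcategory of objects for which some iterate $V\to M^rV$ is zero. For $q\ge0$, put
$$\widetilde K_q(\mathcal C,M)=\ker\big(K_q\operatorname{Nil}(\mathcal C,M)\to K_q(\mathcal C)\big).$$

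Connective $K$-theory commutes with filtered colimits and has the following properties.

* **(K1)** If $\mathcal K\subset\mathcal S$ is a thick subcategory, then $K(\mathcal K)\to K(\mathcal S)\to K(\mathcal S/\mathcal K)$ is a fibre sequence [HLS].
* **(K2)** A stable category with a bounded $t$-structure has the same $K$-theory as its heart [Bar, Theorem 6.1].
* **(K3)** Let $\mathcal A\subset\mathcal B$ be a full subcategory of an abelian category, closed under subobjects, quotients and finite sums. If each object of $\mathcal B$ has a finite filtration with quotients in $\mathcal A$, then $K(\mathcal A)\simeq K(\mathcal B)$ [Qui, Theorem 4].

Topological Hochschild homology $\operatorname{THH}(\mathcal C;M)=\int^{V}\hom(V,MV)$ is also functorial in the pair; see [HNS, HSS]. The forgetful functor and the tautological map $\psi$ form a morphism of pairs $(\operatorname{End}(\mathcal C,M),\mathrm{id})\to(\mathcal C,M)$. Combined with the Dennis trace, this gives a natural map
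$$\operatorname{tr}\colon K(\operatorname{End}(\mathcal C,M))\to\operatorname{THH}(\mathcal C;M).$$
We use the following standard facts.

* **(H1)** For pairs linear over a field $k$, there are natural equivalences
$$\operatorname{THH}(\mathcal C;M)\otimes_{\operatorname{THH}(k)}k\simeq \operatorname{HH}(\mathcal C/k;M),$$
$$\operatorname{THH}(\mathcal C;M)\otimes_{\operatorname{THH}(k)}\operatorname{THH}(\mathcal C';M')\simeq\operatorname{THH}(\mathcal C\otimes_k\mathcal C';M\otimes M').$$
In characteristic zero, $\operatorname{THH}=\operatorname{HH}(-/\mathbb Q)$.
* **(H2)** Nonconnective $K$-theory, $\operatorname{TC}$, and $\operatorname{THH}$ with coefficients send localization sequences to fibre sequences; for coefficients see [HSS, Theorem 3.4]. They therefore satisfy Zariski descent, with supports, for perfect modules over a quasi-coherent algebra [TT; CMNN, Appendix A].
* **(H3)** If $k$ is perfect of characteristic $p$, then $\operatorname{THH}_*(k)=k[u]$ with $u\in\operatorname{THH}_2(\mathbb F_p)$. The cyclotomic Frobenius identifies $\operatorname{THH}(\mathbb F_p)^{tC_p}$ with $\operatorname{THH}(\mathbb F_p)[u^{-1}]$ [NS, §IV.4].
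* **(H4)** Relative $K$-theory and relative $\operatorname{TC}$ agree for nilpotent extensions of rings [DGM, Theorem 7.0.0.2]. Write $\mathbb T$ for the circle group. When $\operatorname{THH}$ is bounded below, [NS] gives
$$\operatorname{TC}=\operatorname{fib}\Big(\mathrm{Fr}-\mathrm{can}\colon \operatorname{THH}^{h\mathbb T}\to\prod_{l\text{ prime}}(\operatorname{THH}^{tC_l})^{h\mathbb T}\Big).$$

## 3. Ghosts annihilate nilpotent $K$-theory

### 3.1. The stable envelope

Fix a pair $(\mathcal D,M)$. Let $\mathcal P$ be the category of additive functors $\mathcal D^{op}\to\mathrm{Sp}$, with its pointwise $t$-structure. Put
$$yV=\hom(-,V),\qquad \nu V=\tau_{\ge0}\,yV,$$
and let $\mathcal S\subset\mathcal P$ be the stable subcategory generated by the $\nu V$. This is the stable envelope of $\mathcal D$ regarded merely as an *additive* category. We recall its properties from [SW] and [Efi, §1.1].

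* We have $\mathcal P=\operatorname{Ind}\mathcal S$. For stable $\mathcal W$, restriction along $\nu$ is an equivalence
$$\operatorname{Fun}^{\rm ex}(\mathcal S,\mathcal W)\simeq\operatorname{Fun}^{\rm add}(\mathcal D,\mathcal W).\tag{2}$$
* The identity of $\mathcal D$ extends to a Verdier quotient $\ell\colon\mathcal S\to\mathcal D$, and $\hom(S,yV)=\hom(\ell S,V)$.
* The kernel $\mathcal K$ of $\ell$ inherits a bounded $t$-structure from $\mathcal P$. Its heart $\mathcal A$ consists of the functors $\operatorname{coker}(\pi_0\nu V\to\pi_0\nu V'')$. If $V'$ is the fibre of $V\to V''$, this cokernel is the total cofibre of $\nu V'\to\nu V\to\nu V''$.

By induction on cones, each $S\in\mathcal S$ is bounded below and has homotopy objects in $\mathcal A$. Likewise, the unit $S\to y\ell S$ is an isomorphism on $\pi_i$ for $i\gg0$.

Extend $M$ to a colimit-preserving endofunctor $\widetilde M$ of $\mathcal P$ with $\widetilde M\nu=\nu M$. It preserves $\mathcal S$ and the connective objects. The description by total cofibres shows that it preserves $\mathcal A$. Every coconnective object of $\mathcal P$ is a filtered colimit of objects $\tau_{\le0}S\in\mathcal K$, so $\widetilde M$ is $t$-exact. Finally, $\widetilde My\simeq yM$, because $yV=\operatorname{colim}_r\nu(V[r])[-r]$.

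**Proposition 3.1.** *The map $\ell_*\colon\widetilde K_q(\mathcal S,\widetilde M)\to\widetilde K_q(\mathcal D,M)$ is an isomorphism for all $q\ge0$.*

*Proof.* We omit the endofunctors from the notation. We first show that
$$\operatorname{Nil}(\mathcal S)/\operatorname{Nil}(\mathcal K)\simeq\operatorname{Nil}(\mathcal D).$$
Essential surjectivity follows by applying $\nu$.

For $N\in\operatorname{Nil}(\mathcal S)$, put $N_r=\tau_{\ge-r}\,y\ell N$. This is again an object of $\operatorname{Nil}(\mathcal S)$, since $\widetilde M$ is $t$-exact and commutes with $y$. For large $r$ the unit factors through a map $N\to N_r$. Its cofibre is bounded and hence lies in $\operatorname{Nil}(\mathcal K)$. By (1) and compactness,
$$\operatorname{colim}_r\hom(N',N_r)=\hom(N',y\ell N)=\hom(\ell N',\ell N)$$
for all $N'\in\operatorname{Nil}(\mathcal S)$. This colimit vanishes for $N'\in\operatorname{Nil}(\mathcal K)$, so it computes the mapping spectrum in the Verdier quotient. This proves full faithfulness.

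By (1) and $t$-exactness, $\operatorname{Nil}(\mathcal K)$ has a bounded $t$-structure. Its heart consists of the nilpotent maps $\psi\colon A\to\widetilde MA$ with $A\in\mathcal A$. The kernels of the iterates of $\psi$ form a finite filtration of $A$, and $\psi$ vanishes on the quotients. By (K2) and (K3), $K(\operatorname{Nil}(\mathcal K))\to K(\mathcal K)$ is an equivalence. Now apply (K1) to the two Verdier sequences. ∎

### 3.2. The vanishing theorem

Let $\mathcal V$ be a small stable category with a bounded $t$-structure and a $t$-exact endofunctor $\Theta$. A natural transformation of exact functors $\mathcal D\to\mathcal V$ is *ghost at $G\in\mathcal D$* if its value at $G$ induces zero on all homotopy objects.

**Theorem 3.2.** *Suppose $\mathcal D$ has countably many isomorphism classes of objects. Let $n\ge1$, $q\geq 0$ and $\alpha\in\widetilde K_q(\mathcal D,M)$. There is $G\in\mathcal D$ with the following property. Let*
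$$(F,\varphi)\colon(\mathcal D,M)\to(\mathcal V,\Theta[n])$$
*be a morphism of pairs such that $\varphi$ is a composite of $n$ transformations of exact functors, each ghost at $G$. Then $(F,\varphi)_*\alpha=0$ in $K_q\operatorname{End}(\mathcal V,\Theta[n])$.*

The idea is that the ghost factorization lets us replace $F$ by a truncation of $F$. By Proposition 3.1 the resulting class does not depend on where we truncate, and truncating far enough gives zero.

*Proof.* Enumerate the objects as $V_1,V_2,\dots$, and suppose the theorem fails. For each $m$, choose a counterexample $(F_m,\varphi_m)$ for $G=V_1\oplus\dots\oplus V_m$, together with its factorization.

*Step 1: a reduced product.* Let
$$\mathcal W=\operatorname{colim}_{a\to\infty}\ \prod_{m\ge a,\ j\in\mathbb Z}\mathcal V,$$
with the componentwise $t$-structure and the componentwise endofunctor $\Theta$. Suspension is an automorphism $\Sigma$ of the pair $(\mathcal D,M)$. The morphisms $(F_m,\varphi_m)\circ\Sigma^j$ assemble to an exact functor $\mathbf F\colon\mathcal D\to\mathcal W$ and a sequence of exact functors
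$$\mathbf FM=\mathbf F_0\to\mathbf F_1\to\dots\to\mathbf F_n=\Theta\mathbf F[n].$$
Each arrow is now ghost at *every* object of $\mathcal D$.

*Step 2: truncation.* Give $\operatorname{Fun}(\mathcal D,\mathcal W)$ the pointwise $t$-structure. The space of maps from $\tau_{\ge i}\mathbf F_i$ to $(\pi_i\mathbf F_{i+1})[i]$ is the discrete set of natural transformations $\pi_i\mathbf F_i\to\pi_i\mathbf F_{i+1}$. Our arrow gives the zero element of this set. It therefore lifts, through a contractible space of choices, to a map
$$\tau_{\ge i}\mathbf F_i\to\tau_{\ge i+1}\mathbf F_{i+1}.$$
Composing these $n$ lifts gives
$$(\tau_{\ge0}\mathbf F)M\to\tau_{\ge n}(\Theta\mathbf F[n])=\Theta(\tau_{\ge0}\mathbf F)[n].$$
The functor $\tau_{\ge0}\mathbf F$ is additive. By (2), these data extend to a morphism of pairs
$$\Psi\colon(\mathcal S,\widetilde M)\to(\mathcal W,\Theta[n]).$$

Let $\widetilde\alpha=\ell_*^{-1}\alpha$, using Proposition 3.1. The construction $\operatorname{End}$ commutes with the products and the filtered colimit defining $\mathcal W$, and $K$-theory commutes with filtered colimits. So $\Psi_*\widetilde\alpha$ has components
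$$c_{m,j}\in K_q\operatorname{End}(\mathcal V,\Theta[n]).$$
They are well defined up to changing the components belonging to finitely many $m$.

*Step 3: shift invariance.* The automorphism $\Sigma$ induces an automorphism $\widetilde\Sigma$ of $(\mathcal S,\widetilde M)$, with $\widetilde\Sigma\nu=\nu\Sigma$ and $\ell\widetilde\Sigma=\Sigma\ell$. It is not the suspension of $\mathcal S$. However, $\Sigma_*\alpha=-\alpha$, so the injectivity of $\ell_*$ gives $\widetilde\Sigma_*\widetilde\alpha=-\widetilde\alpha$.

Precomposing the data of Step 1 with $\Sigma$ amounts to reindexing $j\mapsto j+1$. Reindexing is a $t$-exact automorphism $\sigma$ of $\mathcal W$. The lifts in Step 2 are canonical, so $\Psi\widetilde\Sigma\simeq\sigma\Psi$. Hence, for all sufficiently large $m$,
$$c_{m,j+1}=-c_{m,j}\quad\text{for every }j\in\mathbb Z.\tag{3}$$

*Step 4: the two ends.* The $t$-structure on $\mathcal V$ is bounded. Choose $j_m$ so large that $F_m$, and all functors in the factorization of $\varphi_m$, send $V_1[j_m],\dots,V_m[j_m]$ into $\mathcal V_{\ge n}$. Project $\mathcal W$ to $\operatorname{colim}_a\prod_{m\ge a}\mathcal V$ using the components $(m,j_m)$. After this projection, all truncation maps in Step 2 are equivalences. Thus $\Psi$ becomes the untruncated morphism of pairs composed with $\ell$. It follows that
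$$c_{m,j_m}=\pm(F_m,\varphi_m)_*\alpha\ne0\qquad(m\gg0).$$

Next choose $j'_m$ so negative that $F_m$ sends $V_1[j'_m],\dots,V_m[j'_m]$ into $\mathcal V_{\le-1}$. After projecting to the components $(m,j'_m)$, the functor $\tau_{\ge0}\mathbf F$ is zero, and so is $\Psi$. Hence $c_{m,j'_m}=0$ for $m\gg0$. This contradicts (3). ∎

## 4. Hochschild classes as traces

Let $W$ be a separated scheme of finite type over a field, and let $Z\subset W$ be closed. Let $\mathcal R$ be a quasi-coherent $\mathcal O_W$-algebra. Let $\mathcal N$ be an $\mathcal O_W$-central $\mathcal R$-bimodule, locally free of finite rank on each side. Let $\mathcal D=\operatorname{Perf}_Z(\mathcal R)$ be the category of perfect complexes supported on $Z$, and let $M=\mathcal N[1]\otimes_{\mathcal R}-$.

**Proposition 4.1.** *Let $q\ge0$ and $x\in\operatorname{THH}_q(\mathcal D;M)$. In characteristic $p$, assume that $ux=0$. Then $x=\operatorname{tr}\alpha$ for some $\alpha\in\widetilde K_q(\mathcal D,M)$.*

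*Proof.* A fixed perfect complex has no nonzero maps to sufficiently connective quasi-coherent complexes. Hence $\operatorname{Nil}(\mathcal D,M)=\operatorname{End}(\mathcal D,M)$.

Let $\mathcal E=\operatorname{Perf}_Z(\mathcal R\oplus\mathcal N)$, where $\mathcal N$ has square zero. The boundary map of $0\to\mathcal N\to\mathcal R\oplus\mathcal N\to\mathcal R\to0$ lifts the reduction functor $\mathcal E\to\mathcal D$ to $\operatorname{End}(\mathcal D,M)$. This gives a map
$$c\colon\operatorname{THH}(\mathcal E)\to J:=\operatorname{THH}(\mathcal D;M).$$
By (H2) and (H4), the relative $K$-theory and relative $\operatorname{TC}$ of $\mathcal E\to\mathcal D$ agree. It therefore suffices to lift $x$ to relative $\operatorname{TC}_q$.

Give $\mathcal N$ weight one, and let $H\subset\operatorname{THH}(\mathcal E)$ be the $\mathbb T$-equivariant summand of weight one.

*Claim. The equivariant map $H\to\operatorname{Map}(\mathbb T_+,J)$ adjoint to $c$ is an equivalence.*

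By (H2), we may work with a ring $R$ and a bimodule $N$, without supports. Both sides are bounded below, so in characteristic $p$ we may check the claim modulo $u$. In either characteristic we are reduced to Hochschild complexes over the prime field. There the map has components $c$ and $cB$, where $B$ is Connes' operator.

Up to sign, $c$ is the cap product with the derivation $\delta\colon R\oplus N\to N$ given by projection:
$$c(a_0\otimes a_1\otimes\dots\otimes a_r)=\bar a_0\delta(a_1)\otimes\bar a_2\otimes\dots\otimes\bar a_r .$$
Here bars denote images in $R$. In the weight-one complex, the chains with $a_0\in N$ form a subcomplex $C(R;N)$. On it, $c=0$ and $cB=\mathrm{id}$. The quotient is the shifted Hochschild complex of $R$ with coefficients in the bar resolution of $N$. On this quotient, $c$ is induced by the augmentation of the bar resolution and is a quasi-isomorphism. This proves the claim.

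Consequently $c$ induces an equivalence $H^{h\mathbb T}\simeq J$, and $H^{tC_l}=0$ for all $l$. In characteristic zero all the Tate terms in (H4) vanish, so $x$ lifts.

In characteristic $p$, only $l=p$ contributes. Consider the $\mathbb T$-equivariant $\operatorname{THH}(\mathbb F_p)$-module
$$\Gamma=\operatorname{fib}\big(\mathrm{Fr}\colon\operatorname{THH}(\mathbb F_p)\to\operatorname{THH}(\mathbb F_p)^{tC_p}\big),$$
and take tensor products over $\operatorname{THH}(\mathbb F_p)$. Since $ux=0$, (H3) shows that $x$ lifts to $\Gamma\otimes J$. The claim and the projection formula give $\Gamma\otimes J\simeq(\Gamma\otimes H)^{h\mathbb T}$.

The Frobenius of $\operatorname{THH}(\mathcal E)$ is equivariantly linear over that of $\operatorname{THH}(\mathbb F_p)$. So it is equivariantly null on $\Gamma\otimes H$. The map $\mathrm{can}$ vanishes on $H^{h\mathbb T}$ because $H^{tC_p}=0$. Thus the class in $\pi_qH^{h\mathbb T}$ corresponding to $x$ is killed by $\mathrm{Fr}-\mathrm{can}$, and it lifts to relative $\operatorname{TC}_q$. ∎

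## 5. Passing from $k$-linear to absolute Hochschild homology

The fundamental class lies in $k$-linear Hochschild homology and need not lift to $\operatorname{THH}$. We will multiply it by an auxiliary class to obtain a class in $\operatorname{THH}$.

Let $k$ be either finitely generated over $\mathbb Q$, or countable and perfect of characteristic $p$. Let $\kappa\supset k$ be algebraically closed.

**Proposition 5.1.** *There exist:*

* *a $k$-algebra $\Lambda$ of finite global dimension, also after extension to $\kappa$, which is finite over a central polynomial subalgebra $C$;*
* *a $C$-central $\Lambda$-bimodule $N$, free of finite rank on each side;*

*with the following property. Let $\mathcal U$ be the category of perfect $\Lambda$-complexes supported at the origin of $\operatorname{Spec}C$, and let $\Theta=N\otimes_\Lambda-$. There is a $\operatorname{THH}(k)$-linear map*
$$\eta\colon k[e]\to\operatorname{THH}(\mathcal U;\Theta)$$
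*such that $\eta(1)$ has nonzero image in $\operatorname{THH}_e(\mathcal U_\kappa;\Theta)$. Here $e=\operatorname{trdeg}(k/\mathbb Q)$ in characteristic zero, and $e=-3$ in characteristic $p$.*

The objects of $\mathcal U_\kappa$ have finite-dimensional total homology. This category has a bounded standard $t$-structure, for which $\Theta$ is $t$-exact.

### 5.1. Characteristic zero

Take $\Lambda=C=N=k$. We have $\operatorname{THH}_i(k)=\Omega^i_{k/\mathbb Q}$. This vanishes for $i>e$ and is one-dimensional for $i=e$. Let $\eta$ be the map $k[e]\simeq\tau_{\ge e}\operatorname{THH}(k)\to\operatorname{THH}(k)$. It has the required property because $\Omega^e_{k/\mathbb Q}\to\Omega^e_{\kappa/\mathbb Q}$ is injective.

### 5.2. Characteristic $p$

It suffices to work over $\mathbb F_p$ and find a nonzero element of $\operatorname{THH}_{-3}(\mathcal U;\Theta)$ killed by $u$. Such an element defines a map from $\operatorname{THH}(\mathbb F_p)/u=\mathbb F_p$. It stays nonzero over perfect extension fields by (H1) and (H3). We obtain it from a Lie algebra that does not lift modulo $p^2$.

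For subspaces $U\subsetneq U'$ of $V=\mathbb F_p^3$, put $\mathfrak g_{U'U}=\mathbb F_p$ if $U\neq0$, and put $\mathfrak g_{U'0}=U'$. Make $\mathfrak g=\bigoplus\mathfrak g_{U'U}$ into a nonunital associative algebra as follows. The product
$$\mathfrak g_{U''U'}\otimes\mathfrak g_{U'U}\to\mathfrak g_{U''U}$$
is multiplication of scalars if $U\ne0$, and is given by the inclusion $U'\subset U''$ if $U=0$. All other products are zero. Then $\mathfrak g^4=0$. We also regard $\mathfrak g$ as a Lie algebra under the commutator.

**Lemma 5.2.** *The Lie algebra $\mathfrak g$ has no lift to a Lie algebra that is free over $\mathbb Z/p^2$.*

*Proof.* Give $\mathfrak g_{U'U}$ degree $[U']-[U]$ in the free abelian group on the subspaces of $V$. Choose a homogeneous alternating lift $\mu$ of the bracket. The Jacobi identity for $\mu+p\beta$ is a linear equation in $\beta$, whose linear part preserves degrees and whose constant term has degree zero. So if a lift exists, a graded lift $\widetilde{\mathfrak g}$ exists.

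For $0\ne U\subsetneq V$, put
$$\widetilde U=[\widetilde{\mathfrak g}_{VU},\widetilde{\mathfrak g}_{U0}]\subset\widetilde{\mathfrak g}_{V0}\cong(\mathbb Z/p^2)^3 .$$
This is a direct summand lifting $U$. If $U\subsetneq U'\subsetneq V$, the Jacobi identity for $\widetilde{\mathfrak g}_{VU'}$, $\widetilde{\mathfrak g}_{U'U}$ and $\widetilde{\mathfrak g}_{U0}$ gives $\widetilde U\subset\widetilde U'$. We have thus lifted all points and lines of $\mathbb P^2(\mathbb F_p)$, preserving incidence. Such a lift commutes with joins of distinct points and with intersections of distinct lines.

Von Staudt's classical construction rules this out. Choose coordinates in which the three coordinate points and $(1:1:1)$ have their standard lifts. Then so do the point $(0:1:1)$ and the lines $x_2=0$ and $x_0=x_2$. Projection from $(0:0:1)$ to the line $x_0=x_2$ sends $(1:a:0)$ to $(1:a:1)$. Projection from $(0:1:1)$ to the line $x_2=0$ then sends this point to $(1:a-1:0)$. After $p$ repetitions we find that the lift of $(1:0:0)$ is $(1:-p:0)$, a contradiction. ∎

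Let $\Lambda=U(\mathfrak g)$ and $s=\dim\mathfrak g$. Let $Q=\mathbb F_p\cdot1\oplus\mathfrak g$ be the unitalization of the associative algebra $\mathfrak g$, and let $\rho\colon\Lambda\to Q$ be the natural homomorphism.

Hochschild (co)homology of $\Lambda$ over $\mathbb F_p$ is Lie algebra (co)homology for the adjoint action. Since $\mathfrak g$ is nilpotent, it satisfies Poincaré duality. That is, cap product with a class $[\Lambda]\in\operatorname{HH}_s(\Lambda)$ gives isomorphisms
$$\operatorname{HH}^i(\Lambda;B)\cong\operatorname{HH}_{s-i}(\Lambda;B)\tag{4}$$
for all bimodules $B$.

Write $\Lambda^{\rm env}=\Lambda\otimes_{\mathbb F_p}\Lambda^{op}$, and let $\mathbb S$ be the sphere spectrum. Put $\mathbb D=\Lambda\otimes_{\Lambda\otimes_{\mathbb S}\Lambda^{op}}\Lambda^{\rm env}$, so that $\operatorname{THH}(\Lambda;B)=\mathbb D\otimes_{\Lambda^{\rm env}}B$. By (H1) and (H3), there is a cofibre sequence of bimodules
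$$\mathbb D[2]\xrightarrow{u}\mathbb D\to\Lambda.\tag{5}$$
Let $o\in\operatorname{HH}^3(\Lambda)$ be the composite $\Lambda\to\mathbb D[3]\to\Lambda[3]$.

**Lemma 5.3.** *The class $\rho_*o\in\operatorname{HH}^3(\Lambda;Q)=H^3(\mathfrak g;Q)$ is nonzero.*

*Proof.* The sequence (5) gives an exact sequence
$$\operatorname{Ext}^2_{\Lambda^{\rm env}}(\mathbb D,Q)\to\operatorname{HH}^0(\Lambda;Q)\to\operatorname{HH}^3(\Lambda;Q),$$
in which $1_Q$ maps to $\rho_*o$. The first group is topological Hochschild cohomology, or equivalently Mac Lane cohomology [PW]. It classifies square-zero extensions of rings
$$0\to Q\to\widetilde\Lambda\to\Lambda\to0 .$$
Up to a unit of $\mathbb F_p$, the first map sends such an extension to $p\cdot1_{\widetilde\Lambda}\in Q$. Indeed, by naturality this can be checked after restriction to $\mathbb F_p\subset\Lambda$. There both maps are isomorphisms onto $Q$, natural in $Q$.

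So if $\rho_*o=0$, there is an extension with $p\cdot1_{\widetilde\Lambda}=1_Q$. Let $\mathfrak h\subset\widetilde\Lambda$ be the preimage of $\mathfrak g$. The Lie ring $\mathfrak h/\mathbb F_p1_Q$ is an extension of $\mathfrak g$ by $\mathfrak g$, and multiplication by $p$ induces the identity from the quotient to the kernel. It is therefore a free lift of $\mathfrak g$ to $\mathbb Z/p^2$. This contradicts Lemma 5.2. ∎

*End of the proof of Proposition 5.1.* Choose a basis $x_1,\dots,x_s$ of $\mathfrak g$, and put $t_i=x_i^{p^2}\in\Lambda$. These elements are primitive. Since $\mathfrak g^4=0$, they are central, lie in $\ker\rho$, and act by zero in the adjoint representation on $Q$. By the Poincaré–Birkhoff–Witt theorem, $\Lambda$ is free of finite rank over $C=\mathbb F_p[t_1,\dots,t_s]$.

Let $\Theta$ be the tensor product with the adjoint representation $Q$. It is given by the bimodule $N=Q\otimes\Lambda$, which is $C$-central and free on each side.

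Put $\Lambda_r=\Lambda/(t_1^r,\dots,t_s^r)$. By (4), $R\!\operatorname{Hom}_\Lambda(\Lambda_r,\Lambda)\simeq\Lambda_r^*[-s]$ as bimodules. So the local cohomology of $\Lambda$ at the origin is $\Lambda^\vee[-s]$, where $\Lambda^\vee=\operatorname{colim}_r\Lambda_r^*$. By (H2),
$$\operatorname{THH}(\mathcal U;\Theta)\simeq\operatorname{THH}(\Lambda;B)[-s],\qquad B=Q\otimes\Lambda^\vee .$$

View elements of $B$ as linear maps $f\colon\Lambda\to Q$. An element $x\in\mathfrak g$ acts by
$$(xf)(a)=[x,f(a)]+f(ax),\qquad (fx)(a)=f(xa).$$
These formulas show that $\rho\in B$ is central, so it defines a bimodule map $z\colon\Lambda\to B$. Evaluation at $1$ is a map of adjoint representations $B\to Q$, and its composite with $z$ is $\rho$. By Lemma 5.3, $z_*o\ne0$.

Apply the boundary map of (5) to $z_*[\Lambda]\in\operatorname{HH}_s(\Lambda;B)$. The result is an element of
$$\operatorname{THH}_{s-3}(\Lambda;B)=\operatorname{THH}_{-3}(\mathcal U;\Theta)$$
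that is killed by $u$. Its reduction modulo $u$ is $\pm(z_*o)\cap[\Lambda]$, which is nonzero by (4). ∎

## 6. The fundamental class detects morphisms

Let $Y$ be a proper $k$-scheme and $D\subset Y$ an effective Cartier divisor. Assume that $X=Y\setminus D$ is smooth of pure dimension $d$. Let $L$ be a line bundle on $Y$ with $L|_X\cong\omega_X^{-1}$, and put $P=L[-d]$.

For $E\in\operatorname{Perf}(Y_\kappa)$, define
$$F_E\colon\operatorname{Perf}(Y)\to\operatorname{Perf}(\kappa),\qquad F_E(V)=R\Gamma(Y_\kappa,E\otimes V_\kappa).$$
A map $\varphi\colon E\otimes P\to E$ makes $F_E$ a morphism of pairs $(\operatorname{Perf}Y,P\otimes-)\to(\operatorname{Perf}\kappa,\mathrm{id})$. It therefore induces a map
$$\lambda_\varphi\colon\operatorname{HH}_0(Y/k;P)\to\operatorname{HH}_0(\kappa/k)=\kappa.$$

**Proposition 6.1.** *After replacing $L$ by some $L(rD)$, there is $v\in\operatorname{HH}_0(Y/k;P)$ with the following property. If $f\colon E\to E'$ in $\operatorname{Perf}(Y_\kappa)$ is nonzero on $X_\kappa$, then there is $g\colon E'\otimes P\to E$ with $\lambda_{fg}(v)=1$.*

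*Proof.* We use derived Morita theory [Toë]. Write $\operatorname{Perf}(X)=\operatorname{Perf}(A)$ with $A$ a smooth dg algebra. The dual $A^!$ of the diagonal bimodule corresponds to the kernel $\mathcal O_\Delta^\vee=\Delta_*\omega_X^{-1}[-d]$. For every bimodule $B$ we have
$$\operatorname{HH}(A;B)\simeq R\!\operatorname{Hom}_{A^{\rm env}}(A^!,B).\tag{6}$$
Let $v_X\in\operatorname{HH}_0(X/k;P|_X)$ correspond to the identity of $A^!$. By localization,
$$\operatorname{HH}(X/k;P|_X)=\operatorname{colim}_r\operatorname{HH}(Y/k;P(rD)).$$
So, after twisting $L$, the class $v_X$ extends to a class $v$ on $Y$.

*A pairing.* Consider the bimodule
$$B_{E',E}(V,V')=R\!\operatorname{Hom}_\kappa(F_{E'}V,F_EV').$$
Its Hochschild homology is the coend of $F_{E'}(V)^*\otimes_\kappa F_E(V)$. The $\kappa$-dual of this coend is the complex of natural transformations $F_E\to F_{E'}$, which is $R\!\operatorname{Hom}(E,E')$.

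A map $g\colon E'\otimes P\to E$ gives a bimodule map $R\!\operatorname{Hom}(V,P\otimes V')\to B_{E',E}(V,V')$. Evaluating $f\in\operatorname{Hom}(E,E')$ on $g_*v$ defines a bilinear pairing $\langle f,g\rangle$, natural in $E$ and $E'$. When $E=E'$, the functional corresponding to the identity is the trace. Hence
$$\langle f,g\rangle=\langle\mathrm{id},fg\rangle=\lambda_{fg}(v).$$

Suppose that $E$ and $E'$ have finite support contained in $X_\kappa$. Then $F_E$ and $F_{E'}$ factor through $\operatorname{Perf}(X)$, and the pairing can be computed there using $v_X$. Maps $g$ are the same as bimodule maps $A^!\to B_{E',E}$. By (6), $g\mapsto g_*v_X$ is bijective. So the pairing is perfect for such objects.

*The general case.* Put $\Omega=P\otimes\omega^\bullet_{Y_\kappa}$, so that $\Omega|_{X_\kappa}\cong\mathcal O$. Grothendieck duality gives
$$\operatorname{Hom}(E'\otimes P,E)^*=\operatorname{Hom}(E,E'\otimes\Omega).$$
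By Yoneda, the map $f\mapsto\langle f,-\rangle$ is composition with a morphism $\theta_{E'}\colon E'\to E'\otimes\Omega$, natural in $E'$. By the previous paragraph, $\theta_T$ is invertible when $T$ has finite support in $X_\kappa$.

Let $T$ be a shifted skyscraper sheaf at a closed point of $X_\kappa$. For $h\colon E'\to T$, naturality gives $(h\otimes\Omega)\theta_{E'}=\theta_Th$. The assignment $h\mapsto h\otimes\Omega$ is bijective because $\Omega$ is trivial on $X_\kappa$. Hence $\operatorname{Hom}(\theta_{E'},T\otimes\Omega)$ is bijective for every such $T$. The cone of $\theta_{E'}$ is a bounded coherent complex, so it must vanish on $X_\kappa$.

If $f|_{X_\kappa}\neq0$, it follows that $\theta_{E'}f\neq0$. Thus $\langle f,g\rangle=1$ for some $g$. ∎

## 7. Proof of the main theorem

Keep the notation of Sections 5 and 6. For $G\in\operatorname{Perf}(Y)$, call a morphism $f$ of $\operatorname{Perf}(Y_\kappa)$ a *$G$-ghost* if $H^*(Y_\kappa,f\otimes G_\kappa)=0$.

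**Proposition 7.1.** *In characteristic $p$, assume $d\ge2$. There is $G\in\operatorname{Perf}(Y)$ such that every composite of $d+1$ $G$-ghosts vanishes on $X_\kappa$.*

*Proof.* Put $n=d+1$, and choose $L$ and $v$ as in Proposition 6.1. Since $L[1]=P[n]$, we may regard $v$ as an element of $\operatorname{HH}_n(Y/k;L[1])$.

Take $(\mathcal U,\Theta,\eta)$ from Proposition 5.1. By (H1), tensoring with $\eta$ gives a map
$$\gamma\colon\operatorname{HH}(\mathcal C/k;M)[e]\to\operatorname{THH}(\mathcal C\otimes_k\mathcal U;M\otimes\Theta),$$
natural in the $k$-linear pair $(\mathcal C,M)$. In characteristic $p$, every class in the image of $\gamma$ is killed by $u$.

Now set
$$\mathcal D=\operatorname{Perf}(Y)\otimes_k\mathcal U,\qquad M=L[1]\otimes\Theta .$$
This pair has the form considered in Section 4, with $W=Y\times\operatorname{Spec}C$, $Z=Y\times\{0\}$, $\mathcal R=\mathcal O_Y\boxtimes\Lambda$ and $\mathcal N=L\boxtimes N$. We have $q:=n+e\ge0$; in characteristic $p$ this uses $d\ge2$. By Proposition 4.1, there is a class
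$$\alpha\in\widetilde K_q(\mathcal D,M)\quad\text{with}\quad\operatorname{tr}\alpha=\gamma(v).$$

The category $\mathcal D$ has a classical generator with countable graded endomorphism ring. It therefore has countably many isomorphism classes of objects. Apply Theorem 3.2 to $\alpha$, with $\mathcal V=\mathcal U_\kappa$, to obtain $G'\in\mathcal D$. Let $G\in\operatorname{Perf}(Y)$ be obtained from $G'$ by forgetting the $\Lambda$-action.

Suppose that a composite $f$ of $G$-ghosts
$$E_0\xrightarrow{f_1}E_1\to\cdots\xrightarrow{f_n}E_n$$
is nonzero on $X_\kappa$. By Proposition 6.1, there is $g\colon E_n\otimes P\to E_0$ with $\lambda_{fg}(v)=1$. Consider the composite
$$E_n\otimes L[1]\xrightarrow{(f_1g)[n]}E_1[n]\xrightarrow{f_2[n]}\cdots\xrightarrow{f_n[n]}E_n[n].$$
It makes $F=F_{E_n}\otimes\mathrm{id}_{\mathcal U}$ into a morphism of pairs
$$(F,\varphi)\colon(\mathcal D,M)\to(\mathcal U_\kappa,\Theta[n]).$$
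The transformation $\varphi$ is a composite of $n$ transformations. Each is ghost at $G'$, since this can be checked on underlying complexes of vector spaces. By Theorem 3.2, $(F,\varphi)_*\alpha=0$.

On the other hand, naturality of $\operatorname{tr}$ and $\gamma$ gives
$$\operatorname{tr}\big((F,\varphi)_*\alpha\big)=(F,\varphi)_*\gamma(v)=\gamma(\lambda_{fg}(v))=\gamma(1).$$
This is the image of $\eta(1)$ in $\operatorname{THH}_e(\mathcal U_\kappa;\Theta)$, which is nonzero by Proposition 5.1. We have reached a contradiction. ∎

**Proof of Theorem A.** The lower bound is Rouquier's. For the upper bound we may assume that $X$ is connected. The case $d=0$ is trivial and the case $d=1$ is Orlov's theorem [Orl], so assume $d\geq2$. Let $k_0$ be the ground field and $\kappa$ an algebraic closure of it.

Choose a compactification of $X$ by Nagata's theorem. Write $\omega_X^{-1}=\mathcal O(D_1-D_2)$ with $D_1,D_2$ effective divisors on $X$. Blow up the closures of $D_1$ and $D_2$, and then the boundary. This gives a compactification $Y$ of $X$ whose boundary supports an effective Cartier divisor $D$, and on which $\omega_X^{-1}$ extends to a line bundle $L$.

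The base change of $(Y,D,L)$ to $\kappa$ descends to a subfield $k\subset\kappa$ of the kind considered in Section 5. Proposition 7.1 therefore supplies a perfect complex on $Y_\kappa$. This complex is defined over a finite extension of $k_0$. Let $G\in\operatorname{Perf}(Y)$ be its pushforward from that extension. By the projection formula and faithfully flat base change, every composite of $d+1$ $G$-ghosts in $\operatorname{Perf}(Y)$ vanishes on $X$.

Let $E_0\in\operatorname{Perf}(Y)$. Form the evaluation triangles
$$G^\vee\otimes_{k_0}R\Gamma(Y,E_i\otimes G)\to E_i\to E_{i+1}\qquad(0\le i\le d).$$
Since $Y$ is proper, the first term is a finite sum of shifts of $G^\vee$. Each map $E_i\to E_{i+1}$ is a $G$-ghost. By the octahedral axiom, the fibre of $E_0\to E_{d+1}$ lies in $\langle G^\vee\rangle_{d+1}$. This map vanishes on $X$, so $E_0|_X$ is a direct summand of the restriction of its fibre.

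Every object of $D^b(\operatorname{coh}X)=\operatorname{Perf}(X)$ is a direct summand of some $E_0|_X$ [TT]. Hence $D^b(\operatorname{coh}X)=\langle G^\vee|_X\rangle_{d+1}$. ∎

**Proof of Corollary B.** (1) Lank and Olander [LO] show that the Rouquier dimension of a variety with rational singularities is at most that of a resolution. Combine this with Theorem A and Rouquier's lower bound.

(2) Choose $G$ with $D^b(\operatorname{coh}X)=\langle G\rangle_{d+1}$. In the notation of [Pet], put $\mathcal G=\iota_gG$; Petit proves that this is a compact generator. If $\hbar^r\mathrm{id}_{\mathcal M}=0$, then $\mathcal M$ is a direct summand of the cone of $\hbar^r$. This cone is an $r$-fold extension of the cone of $\hbar$, which is $\iota_g\operatorname{gr}_\hbar\mathcal M\in\langle\mathcal G\rangle_{d+1}$. ∎
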